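\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\def\L{{\bf L}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\R{{\mathbb R}}
\def\D{{\cal D}}
\def\C{{\cal C}}
\def\I{{\cal I}}
\def\Q{{\cal Q}}
\def\Res{{\cal R}}
\def\tv{\mathop{\mathrm{Tot.Var.}}}
\def\dist{\mathop{\mathrm{dist}}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf Quantitative Uniqueness and a Universal Convergence Rate for Hyperbolic Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a strictly hyperbolic $n\times n$ system with genuinely nonlinear or linearly degenerate fields and a strictly convex entropy, Bressan and Guerra proved that entropy solutions with small total variation are unique. We make this theorem quantitative. Every function with small total variation, which satisfies the conservation equations and the entropy inequality up to a weak error $\ve$, stays within $\L^1$ distance $O(\ln|\ln\ve|/|\ln\ve|)$ of the exact solution. Nothing is assumed about its shocks or its local oscillation. The bound follows from an a posteriori estimate, a version of which holds for all strictly hyperbolic systems and also implies the uniqueness theorem of Bressan and De Lellis. We further show that, if one field is genuinely nonlinear, no universal rate can be better than $\ve^{1/3}$. In particular, the rate $\sqrt\ve\,|\ln\ve|$ suggested by Bressan and Guerra does not hold.
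\end{abstract}

\section{Introduction}
\label{sec:1}

Let
\begin{equation}\label{1}
u_t+f(u)_x=0,\qquad u(0,x)=\bar u(x)
\end{equation}
be the Cauchy problem for a strictly hyperbolic system of $n$ conservation laws on the real line, with $f$ smooth near the origin of $\R^n$. By \cite{BiB}, the vanishing viscosity limits form a semigroup $S$. Its domain $\D\subset\L^1(\R;\R^n)$ includes every integrable function whose total variation is small enough, and
\begin{equation}\label{Slip}
\|S_t\bar u-S_s\bar v\|_{\L^1}\le L\bigl(|t-s|+\|\bar u-\bar v\|_{\L^1}\bigr).
\end{equation}

The first results identifying an admissible weak solution with the trajectory $t\mapsto S_t\bar u$ needed a regularity hypothesis in addition to the bound on the total variation \cite{BGo,BLF,BL}. This hypothesis was removed by Chen, Krupa and Vasseur \cite{CKV} for a class of $2\times2$ systems, and by Bressan and Guerra \cite{BGu} for $n\times n$ systems with a strictly convex entropy and genuinely nonlinear or linearly degenerate fields. Bressan and De Lellis \cite{BDL} then treated Liu-admissible solutions of arbitrary strictly hyperbolic systems.

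The proofs in \cite{BDL,BGu} use Lebesgue points and the structure theorem for BV functions, and give no error bound for approximate solutions. In \cite{BGu} a compactness argument shows that $\ve$-approximate solutions with small variation, supported in a fixed interval, converge at some universal rate $\varrho(\ve)$. Estimating $\varrho$ is posed there as an open problem, with the guess $\varrho(\ve)\approx\sqrt\ve\,|\ln\ve|$, modeled on the Glimm scheme and on vanishing viscosity \cite{BM,BY}. The closest quantitative result is due to Bressan, Chiri and Shen \cite{BCS}; see also \cite{GS}. It requires tracing the large shocks of the approximation and measuring its oscillation between them, and a bound on the total variation does not guarantee that the resulting estimate is small.

In this paper we prove an explicit rate which requires only the bound on the total variation. To our knowledge it is the first one for general $n\times n$ systems. Two observations replace the fine properties of BV functions.
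\begin{itemize}
\item[(i)] Suppose that few pairs of waves lie at a distance between $r$ and $R$, with $r\ll R$. Then on an interval of length $R$ the profile is close to a single step $(u^-,u^+)$, and it evolves almost linearly. The relevant matrix is the average of $Df$ between $u^-$ and $u^+$. This covers large and small jumps at once.
\item[(ii)] The total amount of pairs is the square of the total variation. Hence, among $N$ disjoint ranges $]r,R]$, one contains at most a fraction $1/N$ of them.
\end{itemize}
Local comparison with a linear system goes back to \cite{B95}, and was adapted to weak residuals in \cite{BCS}. Selecting a good scale by the pigeonhole principle is a standard device in quantitative differentiation.

We now describe the approximate solutions. For $\vp\in\C^1_c(\R^2)$, let $\|\vp\|$ be the largest of the sup norms of $\vp,\vp_t,\vp_x$, and define the residual
\[
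\Res(\tau,\tau';\vp)\doteq\int (u\vp)(\tau,x)\,dx-\int(u\vp)(\tau',x)\,dx
+\int_\tau^{\tau'}\!\!\int\bigl(u\vp_t+f(u)\vp_x\bigr)\,dx\,dt .
\]
\begin{itemize}
\item[{\bf (A1)}] {\bf (Approximate conservation)} {\it The map $u:[0,T]\to\L^1(\R;\R^n)$ is measurable, $u(0)=\bar u$, and for all $t,t'\in[0,T]$
\begin{equation}\label{AL}
\tv\{u(t)\}\le\delta,\qquad \|u(t)-u(t')\|_{\L^1}\le M\bigl(|t-t'|+\ve\bigr).
\end{equation}
Moreover, if $\tau<\tau'$ are multiples of $\ve$ in $[0,T]$, then for every $\vp\in\C^1_c(\R^2)$}
\begin{equation}\label{res}
|\Res(\tau,\tau';\vp)|\le M\ve\,(\tau'-\tau)\,\|\vp\|.
\end{equation}
\end{itemize}
By a strictly convex entropy we mean a $\C^2$ function $\eta$ with positive definite Hessian, having a flux $q$ such that $\nabla q=\nabla\eta\,Df$. The residual $\Res_\eta$ is defined like $\Res$, with $\eta(u),q(u)$ in place of $u,f(u)$.
\begin{itemize}
\item[{\bf (A2)}] {\bf (Approximate entropy inequality)} {\it For the same $\tau,\tau'$ and every $\vp\ge0$,}
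\begin{equation}\label{rese}
\Res_\eta(\tau,\tau';\vp)\ge-M\ve\,(\tau'-\tau)\,\|\vp\|.
\end{equation}
\end{itemize}
These are the conditions (AL) and (P$_\ve$) of \cite{BCS,BGu}, with the factor $\sup_t\tv\{u(t)\}$ absorbed in $M$. In all statements, $\delta\in\,]0,1]$ is a small constant depending only on the system, while $C$ and $\ve_0$ depend only on the system and on $M$.

\begin{theorem}\label{t:1}
Assume that each characteristic field of (\ref{1}) is genuinely nonlinear or linearly degenerate, and that there is a strictly convex entropy. If $u$ satisfies {\bf (A1)-(A2)} with $0<\ve\le\ve_0$, then
\begin{equation}\label{rate}
\|u(t)-S_t\bar u\|_{\L^1}\le C\,(1+t)\,\frac{\ln|\ln\ve|}{|\ln\ve|}\qquad\hbox{for all }t\in[0,T].
\end{equation}
\end{theorem}

An exact entropy solution with small variation satisfies {\bf (A1)-(A2)} for every $\ve>0$, with a fixed $M$. Letting $\ve\to0$ one thus recovers the theorem in \cite{BGu}.

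Theorem~\ref{t:1} follows from a more precise estimate, involving two functionals of a BV profile $w$. The first one counts pairs of waves. If $\mu=|D_xw|$, set
\[
\Q_{r,R}(w)\doteq(\mu\otimes\mu)\bigl\{(x,y)\,;~r<|x-y|\le R\bigr\}.
\]
The second one detects non-admissible jumps. Let $U_{a,b}(x/t)$ be the vanishing viscosity solution of the Riemann problem with left and right states $a,b$. Its distance at time $1$ from a single jump with speed $\lambda$ is
\[
E(a,b,\lambda)\doteq\int_{-\infty}^\lambda|U_{a,b}(x)-a|\,dx+\int_\lambda^{+\infty}|U_{a,b}(x)-b|\,dx .
\]
Call $\lambda_1(a,b)<\dots<\lambda_n(a,b)$ the eigenvalues of $A(a,b)\doteq\int_0^1Df(a+s(b-a))\,ds$, and let $r_i(a,b)$ be unit eigenvectors depending smoothly on $a,b$. Writing $b-a=\sum_i\sigma_ir_i(a,b)$, set
\begin{align*}
\I(a,b)&\doteq\sum_{i=1}^nE\bigl(a,\,a+\sigma_ir_i(a,b),\,\lambda_i(a,b)\bigr),\\
\Lambda_r(w)&\doteq\frac1{3r}\int\I\bigl(w(x),w(x+3r)\bigr)\,dx .
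\end{align*}
Note that $\I(a,b)=0$ if $a,b$ are joined by a Liu-admissible shock.

\begin{theorem}\label{t:2}
Let $u$ satisfy {\bf (A1)}, let $0<\ve\le r\le R\le1$, and let $t\in[0,T]$.
\begin{itemize}
\item[(i)] For every strictly hyperbolic system,
\begin{equation}\label{est1}
\|u(t)-S_t\bar u\|_{\L^1}\le C\Big\{R+t\Big(\frac rR\Big)^{1/3}
+\ve\!\!\sum_{0\le m\ve\le t}\!\!(\Q_{r,R}+\Lambda_r)\bigl(u(m\ve)\bigr)\Big\}.
\end{equation}
\item[(ii)] If the system is as in Theorem~\ref{t:1} and {\bf (A2)} also holds, then
\begin{equation}\label{est2}
\|u(t)-S_t\bar u\|_{\L^1}\le C\Big\{R+t\Big(\frac rR\Big)^{1/2}
+\ve\!\!\sum_{0\le m\ve\le t}\!\!\Q_{r,R}\bigl(u(m\ve)\bigr)\Big\}.
\end{equation}
\end{itemize}
\end{theorem}

Both theorems are proved in Section~\ref{sec:3}. In Section~\ref{sec:4} we deduce the theorem of \cite{BDL} from (\ref{est1}), and construct approximate solutions whose error has order $\ve^{1/3}$. These disprove the rate guessed in \cite{BGu} and show that the exponent $1/2$ in (\ref{est2}) is optimal. We do not claim that (\ref{rate}) is optimal.

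\section{Preliminary lemmas}
\label{sec:2}

The letters $C,c$ denote positive constants, depending only on the system and on $M$, which may change from line to line. BV functions are taken right continuous. We choose $\delta$ so small that all states considered below lie in a small ball around the origin, and all functions to which $S$ is applied lie in $\D$.

When there is a strictly convex entropy, we use the relative entropy and its flux
\begin{align*}
\eta(w|u^*)&\doteq\eta(w)-\eta(u^*)-\nabla\eta(u^*)(w-u^*),\\
q(w|u^*)&\doteq q(w)-q(u^*)-\nabla\eta(u^*)\bigl(f(w)-f(u^*)\bigr).
\end{align*}
After a change in the unit of time, all wave speeds lie in $[-1,1]$, the propagation speed in (\ref{loc}) below is $1$, and
\begin{equation}\label{rel}
c|w-u^*|^2\le\eta(w|u^*)\le C|w-u^*|^2,\qquad |q(w|u^*)|\le\eta(w|u^*).
\end{equation}
This change multiplies $\ve$, $M$ and $\I$ by fixed factors. It is harmless, because the assumption $\ve\le r$ will be used only in the form $\ve\le Cr$.

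We need three known facts about the semigroup.
\begin{itemize}
\item[{\bf (S1)}] The Lipschitz estimate can be localized \cite{BiB,Bbook}:
\begin{equation}\label{loc}
\|S_t\bar u-S_t\bar v\|_{\L^1([x_1+t,\,x_2-t])}\le L\,\|\bar u-\bar v\|_{\L^1([x_1,x_2])}.
\end{equation}
\item[{\bf (S2)}] For piecewise constant data and small times, $S$ is obtained by patching together the Riemann solutions $U_{a,b}$. These are weak solutions with $\tv\{U_{a,b}\}\le C|b-a|$. A Liu-admissible shock is its own Riemann solution. For genuinely nonlinear or linearly degenerate fields, $U_{a,b}$ is the Lax solution \cite{Bi,BiB}.
\item[{\bf (S3)}] If $\widehat S$ is generated by a nearby flux $\hat f$, then for data with small variation, not necessarily vanishing at infinity,
\[
\|\widehat S_t\bar u-S_t\bar u\|_{\L^1}\le Ct\,\|D\hat f-Df\|_{\L^\infty}\tv\{\bar u\}.
\]
See \cite[Section 16]{BiB}, and also \cite{BiC}.
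\end{itemize}
By {\bf (S1)-(S2)}, for $\lambda,\lambda'\in[-1,1]$ we have
\begin{equation}\label{Elip}
|E(a,b,\lambda)-E(a',b',\lambda')|\le C\bigl(|a-a'|+|b-b'|\bigr)+|b-a|\,|\lambda-\lambda'| .
\end{equation}
We also recall the standard error formula \cite{Bbook}. If $z:[0,\tau]\to\D$ is Lipschitz continuous and $\Gamma(t)\doteq\{x\,;\ |x|\le\ell+\tau-t\}$, with $0<\ell\le\infty$, then
\begin{equation}\label{errest}
\|z(\tau)-S_\tau z(0)\|_{\L^1(\Gamma(\tau))}\le L\int_0^\tau\liminf_{h\to0+}
\frac{\|z(t+h)-S_hz(t)\|_{\L^1(\Gamma(t+h))}}h\,dt .
\end{equation}
It is obtained from (\ref{loc}) by differentiating $t\mapsto\|S_{\tau-t}z(t)-S_\tau z(0)\|_{\L^1(\Gamma(\tau))}$.

For the rest of this section fix two states $u^-,u^+$. Let $A=A(u^-,u^+)$, with eigenvalues $\tilde\lambda_i$, unit right eigenvectors $\tilde r_i$ and dual left eigenvectors $\tilde l_i$. Write
\begin{equation}\label{not}
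\sigma\doteq|u^+-u^-|,\qquad u^+-u^-=\sum_i\sigma_i\tilde r_i,\qquad
G(w)\doteq f(w)-f(u^-)-A(w-u^-).
\end{equation}
The reason for using the averaged matrix is that $G$ vanishes at both states:
\begin{equation}\label{G}
G(u^-)=G(u^+)=0,\qquad |DG(w)|\le C\bigl(\sigma+|w-u^-|\bigr).
\end{equation}
An {\it $i$-front} with left state $a$ and size $s$ is a jump from $a$ to $b=a+s\tilde r_i$, traveling with speed $\tilde\lambda_i$. It solves $z_t+Az_x=0$ exactly. As an approximate solution of (\ref{1}), its error rate and its entropy production are
\begin{align*}
E_i(a,s)&\doteq E(a,b,\tilde\lambda_i),\\
\Theta_i(a,s)&\doteq q(b|u^-)-q(a|u^-)-\tilde\lambda_i\bigl(\eta(b|u^-)-\eta(a|u^-)\bigr).
\end{align*}

\begin{lemma}\label{l:21}
Set $d\doteq|s|+\sigma+|a-u^-|$. Then
\begin{equation}\label{Eb}
E_i(a,s)\le C|s|\,d,\qquad |E_i(a,s)-E_i(u^-,s)|\le C|s|\,|a-u^-| .
\end{equation}
If the system has an entropy, then also
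\begin{equation}\label{Tb}
|\Theta_i(a,s)|\le C|s|\,d^2,\qquad |\Theta_i(a,s)-\Theta_i(u^-,s)|\le C|s|\,d\,|a-u^-| .
\end{equation}
\end{lemma}

\begin{proof}
The function $W(t,x)=U_{a,b}(x/t)$ satisfies $W_t+AW_x=-G(W)_x$. By {\bf (S2)} and (\ref{G}), at each time the right hand side is a measure of mass at most $C|s|d$. The front solves the homogeneous system with the same initial data, so Duhamel's formula gives the first bound in (\ref{Eb}).

For the second one, apply {\bf (S3)} to the flux $\hat f(w)=f(w+a-u^-)$ and to the Riemann data $(u^-,u^-+s\tilde r_i)$. The solution for $\hat f$ is $W-(a-u^-)$, and $|D\hat f-Df|\le C|a-u^-|$.

Finally, setting $w(\xi)=a+\xi\tilde r_i$, we have
\[
\Theta_i(a,s)=\int_0^s\bigl(\nabla\eta(w(\xi))-\nabla\eta(u^-)\bigr)\bigl(Df(w(\xi))-A\bigr)\tilde r_i\,d\xi .
\]
Both factors in the integrand are bounded by $Cd$ and are Lipschitz functions of $a$. This yields (\ref{Tb}).
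\end{proof}

By (\ref{Elip}) and (\ref{Eb}), the function $\I$ is continuous and satisfies $\I(a,b)\le C|b-a|^2$.

In the next lemma, genuinely nonlinear fields are oriented so that the characteristic speed increases in the direction of the eigenvector.

\begin{lemma}\label{l:22}
Let the system be as in Theorem~\ref{t:1}. Fix $j$ and set $\beta\doteq\sum_{i\ne j}|\sigma_i|$.
\begin{itemize}
\item[(i)] If the $j$-th field is linearly degenerate, or if $\sigma_j\le0$, then $E_j(u^-,\sigma_j)\le C\sigma\beta$.
\item[(ii)] Otherwise, $\Theta_j(u^-,\sigma_j)\ge c\,\sigma_j^3-C\sigma^2\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
The equation $\Psi(s)=u^-+s\,r_j(u^-,\Psi(s))$ implicitly defines the $j$-shock curve through $u^-$. The shock speed is $\lambda(s)=\lambda_j(u^-,\Psi(s))$. Put $w=\Psi(\sigma_j)$ and $b=u^-+\sigma_j\tilde r_j$. Then
\[
|w-b|=|\sigma_j|\,\bigl|r_j(u^-,w)-r_j(u^-,u^+)\bigr|\le C\sigma\bigl(|w-b|+\beta\bigr).
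\]
Since $\sigma$ is small, it follows that
\begin{equation}\label{wb}
|w-b|\le C\sigma\beta,\qquad |\lambda(\sigma_j)-\tilde\lambda_j|\le C|w-u^+|\le C\beta .
\end{equation}
In case (i) the jump from $u^-$ to $w$ is admissible, so $E(u^-,w,\lambda(\sigma_j))=0$. The conclusion follows from (\ref{Elip}) and (\ref{wb}).

In case (ii), consider $\theta(s)\doteq q(\Psi(s)|u^-)-\lambda(s)\,\eta(\Psi(s)|u^-)$. Differentiating the Rankine-Hugoniot equations gives $(Df(\Psi)-\lambda)\Psi'=\lambda'(\Psi-u^-)$, and hence the classical identity of Lax
\begin{equation}\label{lax}
\theta'(s)=\lambda'(s)\,\eta\bigl(u^-|\Psi(s)\bigr).
\end{equation}
By genuine nonlinearity $\lambda'\ge c$, so $\theta(\sigma_j)\ge c\sigma_j^3$. By (\ref{wb}), the quantity $\Theta_j(u^-,\sigma_j)=q(b|u^-)-\tilde\lambda_j\eta(b|u^-)$ differs from $\theta(\sigma_j)$ by at most $C\sigma^2\beta$.
\end{proof}

\section{Proof of the theorems}
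\label{sec:3}

Steps 1--9 prove the two parts of Theorem~\ref{t:2} together. We refer to them as case (i) and case (ii). Step 10 proves Theorem~\ref{t:1}.

\step{1} Replace $u(t)$ by $u(\ve\lfloor t/\ve\rfloor)$. By (\ref{AL}) this changes $u(t)$ by at most $2M\ve$ in $\L^1$, and the assumptions remain valid with a larger $M$. We can thus assume that $u$ is constant in time on each interval $[m\ve,(m+1)\ve[$.

Let $\tau$ and $h\le1$ be multiples of $\ve$, with $[\tau,\tau+h]\subseteq[0,T]$, and assume $\rho\doteq r/h\le\rho_0$. Here $\rho_0\le1/4$ is fixed, so that $4\rho_0$ is smaller than all gaps $\lambda_{i+1}(a,b)-\lambda_i(a,b)$. Until the end of step 8 we work with the rescaled function $u(\tau+ht,hx)$, $t\in[0,1]$, still denoted by $u$. It satisfies (\ref{res}), and in case (ii) also (\ref{rese}), with $\ve$ replaced by
\[
\ve'\doteq\ve/h\le C\rho .
\]
The points $t_m=m\ve'\in[0,1]$ will be called grid times. Test functions will be specified only for $t\in[0,1]$; a fixed cutoff in time outside this interval is understood.

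Let $\ell\ge1$ be a parameter, with $\ell=1$ in case (ii). No constant will depend on $\ell$. Consider the window $I\doteq\,]-20\ell,20\ell[$ and, with $\mu_t=|D_xu(t)|$, define
\begin{gather*}
V(t)\doteq\mu_t(I),\qquad P(t)\doteq(\mu_t\otimes\mu_t)\bigl\{(x,y)\in I^2;\ |x-y|>\rho\bigr\},\\
\Lambda_*\doteq\frac1{3\rho}\int_I\I\bigl(u(0,x),u(0,x+3\rho)\bigr)\,dx .
\end{gather*}
Let $e^m\ge0$ be the least constant such that $|\Res(t_m,t_{m+1};\vp)|\le e^m\|\vp\|$ for all $\vp$ supported in $\R\times I$. In case (ii) we also require $\Res_\eta(t_m,t_{m+1};\vp)\ge-e^m\|\vp\|$ for all such $\vp\ge0$. Set $e\doteq\sum_me^m$. Then, at every grid time $t$,
\begin{equation}\label{eloc}
|\Res(0,t;\vp)|\le e\,\|\vp\| .
\end{equation}
In case (ii), the residual of the relative entropy $\eta(\cdot|u^*)$ satisfies
\begin{equation}\label{eloc2}
\Res_\eta(0,t;\vp)-\nabla\eta(u^*)\,\Res(0,t;\vp)\ge-Ce\,\|\vp\|\qquad\hbox{if }\vp\ge0 .
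\end{equation}
Writing $\langle g\rangle\doteq g(0)+g(1)+\int_0^1g(t)\,dt$, define
\[
\gamma\doteq\begin{cases}(\langle V\rangle+e)/\ell&\hbox{in case (i)},\\ \sqrt e&\hbox{in case (ii)},\end{cases}
\qquad
B\doteq\langle P\rangle+\sqrt\rho\,\langle V\rangle+\frac e{\sqrt\rho}+\gamma\bigl(V(0)+\gamma\bigr).
\]
In steps 2--7 we establish the following local estimate.
\begin{itemize}
\item[{\bf (C)}] {\it The norm $\|u(1)-S_1u(0)\|_{\L^1([-\ell,\ell])}$ is at most $C(B+\Lambda_*)$ in case (i), and at most $CB$ in case (ii).}
\end{itemize}

\step{2} Set $\kappa(t)\doteq P(t)/V(t)$, with $\kappa(t)=0$ if $V(t)=0$. Since
\[
P(t)=\int_I\mu_t\bigl(I\setminus[y-\rho,y+\rho]\bigr)\,d\mu_t(y),
\]
there is a closed interval $J(t)$ of length $2\rho$ such that
\begin{equation}\label{core}
\mu_t\bigl(I\setminus J(t)\bigr)\le\kappa(t).
\end{equation}
We take $J$ constant between grid times. No control on its motion will be needed. Observe that $\kappa^2\le\kappa V=P$.

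Let $Z^+$ be one of the intervals $[7\ell,11\ell]$, $[12\ell,16\ell]$ which does not meet $J(0)$. Choose $Z^-$ in the same way among their reflections, and call $H$ the convex hull of $Z^-\cup Z^+$. If $J(0)$ lies between $Z^-$ and $Z^+$, let $y$ be its midpoint. Otherwise $J(0)\cap H=\emptyset$, and we take $y=0$. In both cases
\begin{equation}\label{H}
\mu_0\bigl(H\setminus[y-\rho,y+\rho]\bigr)\le\kappa(0).
\end{equation}
By averaging, we find $x_0\in\,]y-2\rho,y-\rho[$ such that the states
\[
u^-\doteq u(0,x_0),\qquad u^+\doteq u(0,x_0+3\rho)
\]
satisfy
\begin{equation}\label{ILa}
\I(u^-,u^+)\le3\Lambda_* .
\end{equation}
From now on the notation (\ref{not}) refers to these two states. We have $\sigma\le V(0)\le1$, and $|u(0,x)-u^\pm|\le\kappa(0)$ for $x\in Z^\pm$.

\step{3} We show that the same two states describe $u$ at all later times. Set
\[
\omega(t)\doteq\kappa(0)+\kappa(t)+\gamma .
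\]
We claim that for every $t\in[0,1]$ there are points $x^\pm\in Z^\pm\setminus J(t)$ with
\begin{equation}\label{pin}
|u(t,x^\pm)-u^\pm|\le C\omega(t).
\end{equation}
It suffices to find $x^+$, for a grid time $t$.

In case (i), take a subinterval of $Z^+$ of length $\ell$, disjoint from $J(t)$. Let $\psi(x)\ge0$ be supported there, with $\int\psi\,dx=1$ and $|\psi|+|\psi'|\le C/\ell$. Since $|\int f(u(s))\psi'\,dx|\le CV(s)/\ell$, from (\ref{eloc}) we get
\[
\Big|\int\bigl(u(t,x)-u(0,x)\bigr)\psi(x)\,dx\Big|\le C\gamma .
\]
On this subinterval $u(t)$ oscillates by at most $\kappa(t)$, while $|u(0)-u^+|\le\kappa(0)$. Hence any of its points satisfies (\ref{pin}).

In case (ii) we use the finite propagation speed of the relative entropy, as in \cite[Lemma 2.1]{BGu}. Write $Z^+=[\xi-2,\xi+2]$ and take $\vp(s,x)=\psi(|x-\xi|+s)$, where $\psi$ is smooth and nonincreasing, equal to $1$ on $]-\infty,3/2]$ and to $0$ on $[2,+\infty[$. By (\ref{rel}) one has $\eta(u|u^+)\vp_s+q(u|u^+)\vp_x\le0$. Therefore (\ref{eloc2}) gives
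\[
\int_{\xi-1/2}^{\xi+1/2}|u(t,x)-u^+|^2\,dx\le C\bigl(\kappa(0)^2+e\bigr).
\]
Since $J(t)$ has length at most $1/2$, (\ref{pin}) holds also in this case.

Every point of $[x^-,x^+]\setminus J(t)$ is joined to $x^-$ or to $x^+$ by a segment which avoids $J(t)$. From (\ref{core}) and (\ref{pin}) we thus obtain
\begin{equation}\label{two}
\dist\bigl(u(t,x),\{u^-,u^+\}\bigr)\le C\omega(t)\qquad\hbox{if }|x|\le7\ell,\ x\notin J(t).
\end{equation}
In addition, (\ref{pin}) implies
\begin{equation}\label{sup}
\sigma\le V(t)+C\omega(t),\qquad \sup_{x\in I}|u(t,x)-u^-|\le V(t)+C\omega(t).
\end{equation}
We now have the three inequalities
\begin{gather*}
\omega(t)^2\le3\bigl(P(0)+P(t)+\gamma^2\bigr),\qquad
\sigma\bigl(\kappa(0)+\gamma\bigr)\le P(0)+V(0)\gamma,\\
\sigma\kappa(t)\le P(t)+C\omega(t)^2 .
\end{gather*}
Together they yield
\begin{equation}\label{key}
\bigl\langle(\sigma+\omega)\,\omega\bigr\rangle\le CB .
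\end{equation}

\step{4} Next, we compare $u$ with a piecewise constant solution of the linear system. By (\ref{H}) there is a step function $p$ on $H$, with finitely many jumps, vanishing on $[y-\rho,y+\rho]$ and with total variation at most $C\kappa(0)$, such that
\[
\bar z(x)\doteq\begin{cases}u^-+p(x)&\hbox{if }x\in H,\ x<y,\\ u^++p(x)&\hbox{if }x\in H,\ x\ge y,\\ 0&\hbox{if }x\notin H\end{cases}
\]
satisfies
\begin{equation}\label{z0}
\|\bar z-u(0)\|_{\L^1(H)}\le3\rho V(0)\le 3B.
\end{equation}
Let $z$ solve $z_t+Az_x=0$ with $z(0)=\bar z$. Its total variation is bounded by a multiple of $\delta$ depending only on $f$, hence $z(t)\in\D$. Inside $[0,1]\times[-7\ell,7\ell]$, the fronts of $z$ are of two kinds. There are fronts issuing from $y$, of sizes $\sigma_1,\dots,\sigma_n$, and fronts generated by $p$, of total size at most $C\kappa(0)$. We claim that
\begin{equation}\label{lin}
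\int_{-5\ell}^{5\ell}|u(t,x)-z(t,x)|\,dx\le C\bigl(B+\sqrt\rho\,V(t)\bigr)\qquad\hbox{for all }t\in[0,1].
\end{equation}
Between grid times the left hand side changes by at most $C\ve'V(0)\le CB$. We can thus assume that $t$ is a grid time.

Fix $i$ and put $w=\tilde l_i\cdot(u(t)-z(t))$. Let $\psi$ be the convolution of ${\bf 1}_{[-5\ell,5\ell]}\,{\rm sign}\,w$ with a standard even mollifier of radius $\sqrt\rho$. Then $|\psi|\le1$, $|\psi'|\le C/\sqrt\rho$, and
\begin{equation}\label{moll}
\begin{split}
\int_{-5\ell}^{5\ell}|w|\,dx&\le\int w\psi\,dx+\sqrt\rho\,\tv\bigl\{w\,;\ ]-6\ell,6\ell[\,\bigr\}\\
&\le\int w\psi\,dx+C\sqrt\rho\,\bigl(V(0)+V(t)\bigr).
\end{split}
\end{equation}
The test function $\vp(s,x)=\psi(x+\tilde\lambda_i(t-s))$ vanishes for $|x|\ge7\ell$, $s\in[0,t]$. Since $\tilde l_i\cdot(f(u)-\tilde\lambda_iu)$ and $\tilde l_i\cdot G(u)$ differ by a constant,
\begin{equation}\label{dual}
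\int w\psi\,dx=\tilde l_i\cdot\Big\{\int\bigl(u(0)-\bar z\bigr)\vp(0)\,dx-\Res(0,t;\vp)+\int_0^t\!\!\int G(u)\,\vp_x\,dx\,ds\Big\}.
\end{equation}
By (\ref{z0}) and (\ref{eloc}), the first two terms are bounded by $CB$.

For the third term, write $G(u(s))=G_1+G_2$, where $G_1$ vanishes on $J(s)$ and $G_2$ vanishes outside $J(s)$. By (\ref{G}) and (\ref{two}), for $|x|\le7\ell$ and $x\notin J(s)$ we have $|G(u)|\le C(\sigma+\omega)\omega$ and $|u-u^-|\le C(\sigma+\omega)$. The first bound controls the jumps of $G_1$ at the endpoints of $J(s)$. The second one, with (\ref{G}) and (\ref{core}), controls the remaining variation. Hence
\[
\tv\bigl\{G_1\,;\ ]-7\ell,7\ell[\,\bigr\}\le C\bigl(\sigma+\omega(s)\bigr)\omega(s).
\]
On the other hand, (\ref{G}) and (\ref{sup}) give
\[
\|G_2\|_{\L^1(I)}\le C\rho\,\bigl(V(s)+\omega(s)\bigr)^2\le C\rho\,\bigl(V(s)+\omega(s)^2\bigr).
\]
We integrate by parts in the term containing $G_1$, and use $|\vp_x|\le C/\sqrt\rho$ in the term containing $G_2$. By (\ref{key}), the last integral in (\ref{dual}) is then bounded by $CB$. Inserting this in (\ref{moll}) and summing over $i$, we obtain (\ref{lin}).

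\step{5} We now compare $z$ with the semigroup. Except at finitely many times, the fronts of $z$ are at distinct points. By {\bf (S2)}, the integrand in (\ref{errest}), with $\tau=1$, is then bounded by the sum ${\cal E}(t)$ of the error rates $E_i(a,s)$ of the fronts located in $\{|x|\le\ell+1-t\}$. Using also (\ref{loc}), (\ref{z0}) and (\ref{lin}), we get
\begin{equation}\label{fronts}
\|u(1)-S_1u(0)\|_{\L^1([-\ell,\ell])}\le CB+L\int_0^1{\cal E}(t)\,dt .
\end{equation}
If $|y|>2\ell$, only the fronts generated by $p$ contribute to ${\cal E}$. By (\ref{Eb}),
\[
{\cal E}(t)\le C\kappa(0)\bigl(\sigma+\kappa(0)\bigr)\le CB,
\]
and {\bf (C)} is proved. In the next two steps we assume $|y|\le2\ell$.

\step{6} Choose $j$ so that $|\sigma_j|$ is maximal, and set
\[
\beta\doteq\sum_{i\ne j}|\sigma_i|,\qquad \alpha\doteq\beta+\kappa(0).
\]
The linear system splits the step at $y$ into $n$ fronts, while by (\ref{two}) the function $u(1)$ is close to only two states. This forces $\beta$ to be small.

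Indeed, for $1\le m<n$, on the interval $]y+\tilde\lambda_m,\,y+\tilde\lambda_{m+1}[$ the function $z(1)$ is within $C\kappa(0)$ of the state $w_m\doteq u^-+\sum_{i\le m}\sigma_i\tilde r_i$. By the choice of $\rho_0$, at least half of this interval lies outside $J(1)$. Hence (\ref{two}) and (\ref{lin}) imply
\[
\dist\bigl(w_m,\{u^-,u^+\}\bigr)\le C\bigl(\omega(1)+B\bigr).
\]
Given $i\ne j$, take $m=\min\{i,j\}$. One of the vectors $w_m-u^-$, $u^+-w_m$ has the component $\sigma_i$, and the other has the component $\sigma_j$. The above distance is therefore at least $c|\sigma_i|$. We conclude that $\beta\le C(\omega(1)+B)$. Since also $\beta\le C\sigma$, from (\ref{key}) it follows that
\begin{equation}\label{alpha}
(\sigma+\alpha)\,\alpha\le CB .
\end{equation}

Call the $j$-front issuing from $y$ the main front. Its left state remains within $C\alpha$ of $u^-$. All other fronts in $[-7\ell,7\ell]$ have total size at most $C\alpha$, and their left states are within $C(\sigma+\alpha)$ of $u^-$. By (\ref{Eb}) and (\ref{alpha}),
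\begin{equation}\label{main}
{\cal E}(t)\le E_j(u^-,\sigma_j)+C(\sigma+\alpha)\alpha\le E_j(u^-,\sigma_j)+CB .
\end{equation}
By (\ref{ILa}) we have $E_j(u^-,\sigma_j)\le\I(u^-,u^+)\le3\Lambda_*$. This proves {\bf (C)} in case (i).

\step{7} In case (ii) we must show that $E_j(u^-,\sigma_j)\le CB$. By Lemma~\ref{l:22}(i) and (\ref{alpha}), we can assume that the $j$-th field is genuinely nonlinear and $\sigma_j>0$, so that $\sigma_j\ge\sigma/n$. By (\ref{Eb}) it then suffices to prove
\begin{equation}\label{sig}
\sigma^2\le CB .
\end{equation}
This is clear if $\sigma$ does not exceed one of the numbers $\alpha$, $\sqrt\rho$, $\sqrt B$, because $\alpha^2\le CB$ and $\sigma\sqrt\rho\le V(0)\sqrt\rho\le B$. We thus assume
\begin{equation}\label{big}
\sigma>\max\bigl\{\alpha,\sqrt\rho,\sqrt B\bigr\}.
\end{equation}
Take a test function $0\le\vp\le1$ with $\|\vp\|\le C$, supported in $\Delta\doteq\,]0,1[\,\times\,]y-2,y+2[$ and equal to $1$ on $[1/3,2/3]\times[y-1,y+1]$. Define
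\[
{\cal F}(w)\doteq\iint\bigl(\eta(w|u^-)\,\vp_t+q(w|u^-)\,\vp_x\bigr)\,dx\,dt .
\]
Since $e\le\sqrt\rho\,B\le\sigma B$, the inequality (\ref{eloc2}) yields
\begin{equation}\label{Fu}
{\cal F}(u)\ge-C\sigma B .
\end{equation}
The quantity $-{\cal F}(z)$ is the sum of the integrals $\int\vp\,\Theta_i\,dt$ along the fronts of $z$. By (\ref{Tb}) and Lemma~\ref{l:22}(ii), the main front has production at least $c\sigma^3-C\sigma^2\alpha$. The productions of the other fronts add up, in absolute value, to at most $C\sigma^2\alpha$. By (\ref{alpha}),
\begin{equation}\label{Fz}
{\cal F}(z)\le-c\sigma^3+C\sigma B .
\end{equation}
On $\Delta$ we have $|z-u^-|\le C\sigma$. Since the gradients of $\eta(\cdot|u^-)$ and $q(\cdot|u^-)$ are Lipschitz continuous and vanish at $u^-$,
\[
|{\cal F}(u)-{\cal F}(z)|\le C\iint_\Delta\bigl(\sigma+|u-z|\bigr)\,|u-z|\,dx\,dt .
\]
By (\ref{big}), $\omega(t)\le2\sigma+\kappa(t)$. Outside $J(t)$, (\ref{two}) thus gives $|u-z|\le C(\sigma+\kappa(t))$. Inside $J(t)$, (\ref{sup}) gives $|u-z|\le C(V(0)+V(t))$. Using (\ref{lin}), together with $\kappa V=P$ and $\int_0^1\kappa\,dt\le\sqrt B$, we find
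\begin{align*}
|{\cal F}(u)-{\cal F}(z)|&\le C\int_0^1\bigl(\sigma+\kappa(t)\bigr)\bigl(B+\sqrt\rho\,V(t)\bigr)\,dt+C\rho\,\langle V\rangle\\
&\le C\bigl(\sigma+\sqrt B+\sqrt\rho\bigr)B\ \le\ C\sigma B .
\end{align*}
With (\ref{Fu})--(\ref{Fz}), this implies $\sigma^3\le C\sigma B$. Hence (\ref{sig}) holds, and the proof of {\bf (C)} is complete.

\step{8} Apply {\bf (C)} on each translated window $I_k=I+2k\ell$, $k\in\mathbb Z$, marking the corresponding quantities with the index $k$. The windows split into $20$ families, each made of disjoint intervals. Therefore
\[
\sum_kV_k(t)\le20\delta,\qquad\sum_kP_k(t)\le20\,\Q_{\rho,40\ell}(u(t)),\qquad\sum_k\Lambda_{*,k}\le20\,\Lambda_\rho(u(0)).
\]
The residuals are summed as in \cite{BCS}. Fix a time step $[t_m,t_{m+1}]$ and one component of $\Res$. In finitely many windows of one family, take test functions of norm at most $1$, with signs chosen so that this component is nonnegative on each of them. Their sum still has norm at most $1$, so by (\ref{res}) their residuals add up to at most $M(\ve')^2$. The same argument applies to $-\Res_\eta$, with nonnegative test functions. Taking suprema we obtain $\sum_ke_k^m\le C(\ve')^2$. Since there are $1/\ve'$ time steps,
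\[
\sum_ke_k\le C\ve'\le C\rho .
\]
It follows that $\sum_k\gamma_k(V_k(0)+\gamma_k)$ is at most $C/\ell$ in case (i). In case (ii) it is at most $C\sqrt\rho$, by the Cauchy-Schwarz inequality.

We now return to the original variables, and set
\[
\begin{array}{lll}
F(t)\doteq(\Q_{r,R}+\Lambda_r)(u(t)),\quad&\vartheta\doteq\sqrt{r/h}+1/\ell\quad&\hbox{in case (i)},\\[1mm]
F(t)\doteq\Q_{r,R}(u(t)),&\vartheta\doteq\sqrt{r/h}&\hbox{in case (ii)}.
\end{array}
\]
Provided that $40\ell h\le R$, we have proved
\begin{equation}\label{strip}
\|u(\tau+h)-S_hu(\tau)\|_{\L^1}\le C\Big(hF(\tau)+hF(\tau+h)+\int_\tau^{\tau+h}F(s)\,ds+h\vartheta\Big).
\end{equation}

\step{9} By (\ref{Slip}) and (\ref{AL}) one always has $\|u(t)-S_t\bar u\|_{\L^1}\le C(t+\ve)$. In proving Theorem~\ref{t:2} we can thus assume that $t\ge R$ and that $r/R$ is smaller than a fixed constant. Take $\ell=(R/r)^{1/3}$ in case (i) and $\ell=1$ in case (ii). Let $h=N\ve$ be the largest multiple of $\ve$ not exceeding $R/(40\ell)$. Then $h\ge R/(80\ell)$ and $r/h\le\rho_0$. Moreover $\vartheta\le C(r/R)^{1/3}$ in case (i), and $\vartheta\le C(r/R)^{1/2}$ in case (ii).

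For $\nu\in\{0,\dots,N-1\}$, divide $[0,t]$ at the times $\tau_i=\nu\ve+ih\le t$, $i\ge0$. By (\ref{Slip}), the total error is at most $L$ times the sum of the errors on the subintervals. The two incomplete subintervals at the ends contribute at most $Ch$. On the others we use (\ref{strip}), and obtain
\[
\|u(t)-S_t\bar u\|_{\L^1}\le C\Big(h+t\vartheta+\int_0^tF(s)\,ds+h\sum_iF(\tau_i)\Big).
\]
The average over $\nu$ of the last term is $\ve\sum_{0\le m\ve\le t}F(m\ve)$. This quantity also bounds the integral, because $F$ is constant on each time step. Theorem~\ref{t:2} is proved.

\step{10} Let $\zeta\doteq|\ln\ve|$ be large, and set
\[
R_k\doteq\zeta^{-2k},\qquad K\doteq\Big\lfloor\frac\zeta{2\ln\zeta}\Big\rfloor-1 ,
\]
so that $R_{K+1}\ge\ve$. The ranges $]R_{k+1},R_k]$ are disjoint. Hence at every time $s$
\[
\sum_{k=1}^K\Q_{R_{k+1},R_k}(u(s))\le\delta^2 .
\]
Write (\ref{est2}) with $r=R_{k+1}$, $R=R_k$, and average over $k=1,\dots,K$. This gives
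\[
\|u(t)-S_t\bar u\|_{\L^1}\le C\Big(\frac1{\zeta^2}+\frac t\zeta+\frac{t+\ve}K\Big)\le C(1+t)\,\frac{\ln\zeta}\zeta ,
\]
which is Theorem~\ref{t:1}.\qed

\section{Concluding remarks}
\label{sec:4}

The consistency conditions in {\bf (A1)-(A2)} are verified in \cite{BCS} for the Godunov and Lax-Friedrichs schemes, for backward Euler approximations and for periodic mollifications. For these methods, Theorem~\ref{t:1} provides an explicit error bound as long as the computed total variation stays below $\delta$.

For exact weak solutions, with no admissibility condition, (\ref{est1}) takes the following form.

\begin{corollary}\label{c:1}
Let (\ref{1}) be strictly hyperbolic, and let $u:[0,T]\to\L^1$ be a continuous weak solution with $\tv\{u(t)\}\le\delta$ for all $t$. Then
\begin{equation}\label{exact}
\|u(t)-S_t\bar u\|_{\L^1}\le C\int_0^t\sum_{x\in\R}\I\bigl(u(s,x-),u(s,x+)\bigr)\,ds .
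\end{equation}
\end{corollary}

\begin{proof}
By \cite[Theorem 4.3.1]{D}, $u$ is Lipschitz continuous with values in $\L^1$. Hence all its time translates satisfy {\bf (A1)} for every $\ve$, with a fixed $M$. Apply (\ref{est1}) to $u(s_0+\cdot)$ at time $t-s_0$, average over $s_0\in[0,\ve[$, and let $\ve\to0$. This yields (\ref{est1}) with the last term replaced by $\int_0^t(\Q_{r,R}+\Lambda_r)(u(s))\,ds$.

Now take $R=\sqrt r$ and let $r\to0$. For each BV function $w$ we have $\Q_{r,\sqrt r}(w)\to0$, because the sets $\{0<|x-y|\le\sqrt r\}$ decrease to the empty set. Moreover,
\[
\Lambda_r(w)\to\sum_x\I\bigl(w(x-),w(x+)\bigr).
\]
Indeed, fix $d>0$. By the continuity of $\I$, the points $x$ such that $]x,x+3r]$ contains a given jump larger than $d$ contribute, in the limit, the corresponding term of the sum. Since $\I(a,b)\le C|b-a|^2$, for small $r$ all other points contribute at most $Cd\,\tv\{w\}$. Both functionals are bounded by $C\delta^2$, so (\ref{exact}) follows by dominated convergence.
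\end{proof}

For a.e.~$s$, every jump of $u(s,\cdot)$ is an approximate jump of $u$ and satisfies the Rankine-Hugoniot equations. If these jumps are Liu-admissible, the right hand side of (\ref{exact}) vanishes. For smooth fluxes, we thus recover the uniqueness theorem of \cite{BDL}.

We turn to a lower bound. The example rests on the fact that (\ref{rese}) allows the entropy produced at one jump to be offset by the entropy dissipated at a nearby one.

\begin{proposition}\label{p:1}
Let the system be as in Theorem~\ref{t:1}, with at least one genuinely nonlinear field, and let $M,T>0$. There is $c_T>0$ such that, for every small $\ve$, some function $u$ satisfying {\bf (A1)-(A2)} has
\[
\sup_{t\in[0,T]}\|u(t)-S_tu(0)\|_{\L^1}\ge c_T\,\ve^{1/3}.
\]
Its support is contained in a bounded set independent of $\ve$.
\end{proposition}

\begin{proof}
{\bf 1.} Let the $j$-th field be genuinely nonlinear. Take $\Psi$ and $\theta$ as in the proof of Lemma~\ref{l:22}, with $u^-=0$. For small $s>0$ set $b=\Psi(s)$ and $\lambda=\lambda_j(0,b)$. The jump from $b$ on the left to $0$ on the right is an admissible shock with speed $\lambda$. Let $N=\lfloor\min\{\delta,M\}/(2s)\rfloor$ and
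\[
u(t,x)\doteq\begin{cases}b&\hbox{if }\ x-\lambda t\in[2ks,(2k+1)s[\ \hbox{ for some }k\in\{0,\dots,N-1\},\\ 0&\hbox{otherwise}.\end{cases}
\]
This is an exact weak solution with total variation $2Ns$, and it satisfies {\bf (A1)}. Its jumps come in pairs at distance $s$, with entropy productions $\theta(s)$ and $-\theta(s)$. By (\ref{lax}), $|\theta(s)|\le Cs^3$. Therefore
\[
|\Res_\eta(\tau,\tau';\vp)|\le|\theta(s)|\,Ns\,(\tau'-\tau)\,\|\vp_x\|_{\L^\infty}\le Cs^3(\tau'-\tau)\,\|\vp\| .
\]
Thus {\bf (A2)} holds if $s=c\,\ve^{1/3}$, with $c$ small.

{\bf 2.} Shock and rarefaction curves have second order contact. Hence there is a state $b'$ on the $j$-rarefaction curve from $0$ with $|b'-b|\le Cs^3$. Let $w$ consist of centered rarefactions from $0$ to $b'$, issuing from the points $2ks$, and of jumps from $b'$ to $0$ with speed $\lambda$, issuing from the points $(2k+1)s$. All their speeds are within $Cs$ of $\lambda$. These waves therefore remain separated up to a time $t_0\in\,]0,T]$ independent of $s$.

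The rarefactions are exact, and $E(b',0,\lambda)\le Cs^3$ by (\ref{Elip}). From (\ref{Slip}) and (\ref{errest}) we get
\[
\|w(t_0)-S_{t_0}u(0)\|_{\L^1}\le CNs^3\le Cs^2 .
\]
Inside each fan, on a set of length at least $c\,s\,t_0$, the values of $w(t_0)$ have distance at least $s/4$ from both $0$ and $b$. Hence
\[
\|w(t_0)-u(t_0)\|_{\L^1}\ge cNs^2t_0\ge c\,s\,t_0 .
\]
For small $s$, the last two inequalities prove the proposition.
\end{proof}

In this example the total variation is bounded away from zero, so the factor $\sup_t\tv\{u(t)\}$ appearing in the definitions of \cite{BCS,BGu} affects only the constants. When a genuinely nonlinear field is present, the best universal rate on $[0,T]$ thus satisfies
\begin{equation}\label{both}
c_T\,\ve^{1/3}\ \le\ \varrho(\ve)\ \le\ C(1+T)\,\frac{\ln|\ln\ve|}{|\ln\ve|}\,.
\end{equation}
In particular, the rate $\sqrt\ve\,|\ln\ve|$ fails already for Burgers' equation. This concerns the whole class of $\ve$-approximate solutions; a specific scheme may converge faster.

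For the same example, $\Q_{\ve,s/2}(u(t))=0$. Hence (\ref{est2}), with $r=\ve$ and $R=s/2$, gives the matching upper bound $O(\ve^{1/3})$. If $1/2$ could be replaced by a larger exponent $p$, the choice $R=\ve^{p/(1+p)}$ would contradict Proposition~\ref{p:1}. More generally, (\ref{est2}) yields the rate $\ve^{1/3}$ whenever the time average of $\Q_{r,R}$ is $O(R)$ for some $r\approx\ve$, $R\approx\ve^{1/3}$. This holds, for instance, if the profiles are uniformly Lipschitz outside layers of width $r$ which are more than $R$ apart. The condition is checked on each profile separately, without following shocks in time.

The gap in (\ref{both}) remains open. We do not know whether $\varrho(\ve)$ is bounded by a positive power of $\ve$ for every $n\times n$ system.

\end{document}
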